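\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Car}{\mathcal{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Hi}{\mathrm{H}_{\mathrm{inv}}}
\DeclareMathOperator{\Ho}{H}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{Assumption}[theorem]{Notation and Assumptions}
\newtheorem{conjecture}[theorem]{Conjecture}
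\numberwithin{equation}{section}

\title[Modularity of Optimal Tame Towers]{Modularity of Optimal Tame Towers with Unbounded Ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Elkies conjectured that every recursive tower of curves attaining the
Drinfeld--Vl\u{a}du\c{t} bound is modular. We prove this in odd
characteristic for all tame towers with unbounded ramification: such a tower
is the reduction of a tower of congruence modular curves. The proof lifts the
defining correspondence to the Witt vectors, together with a Kronecker
congruence relation. In every characteristic $p$, we also show that a tame
recursive tower with unbounded ramification has limit at most $p-1$, whatever
the finite field of definition.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective geometrically connected curve over a finite
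field $k$ of characteristic $p$. Let $X_1$ be the normalization of a curve in
$X\times X$ whose projections $f,g\colon X_1\to X$ are finite and separable.
Put $X_0=X$, and let $X_n$ be the normalization of the $n$-fold fibre product
$X_1\times_{g,X,f}\cdots\times_{g,X,f}X_1$. It has projections
$\pr_0,\dots,\pr_n$ to $X$, and forgetting the last coordinate gives a map
$X_{n+1}\to X_n$. The system $X_\bullet$ is a \emph{recursive tower} if every
$X_n$ is geometrically connected and the genus $\gen(X_n)$ tends to infinity.
Its \emph{limit} is
\[
 \lambda=\lim_{n\to\infty}\#X_n(k)/\gen(X_n).
\]
For $k=\F_{q^2}$ one has $\lambda\le q-1$~\cite{DV}, and the tower is
\emph{optimal} if equality holds.

Garcia and Stichtenoth found the first explicit optimal recursive
towers~\cite{GS1}. Elkies identified their examples with reductions of
modular towers~\cite{E1,E2}. His closing speculation in~\cite{E1} is now
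known as the modularity conjecture.

\begin{conjecture}[Elkies]\label{conj}
Every optimal recursive tower is the reduction of a tower of elliptic,
Shimura or Drinfeld modular curves.
\end{conjecture}

A tower is \emph{tame} if all maps $X_{n+1}\to X_n$ are tamely ramified. It
has \emph{unbounded ramification} if the ramification indices of the maps
$X_n\to X_0$ are unbounded, for instance if some point is totally ramified.
Drinfeld modular towers are wildly ramified at their cusps, and towers of
compact Shimura curves have bounded ramification. For tame towers with
unbounded ramification the conjecture therefore predicts elliptic modular
curves.

\begin{defi}\label{def:modular}
A recursive tower is \emph{arithmetic} if it lifts to a tower of smooth
projective curves over the Witt ring $W(k)$ which, after an embedding
$W(k)\subset\C$, becomes the tower of compactifications of
\begin{equation}\label{eq:Gamma-n}
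 \Gamma_n\backslash\HH,\qquad
 \Gamma_n=\Gamma\cap\gamma^{-1}\Gamma\gamma\cap\dots\cap\gamma^{-n}\Gamma\gamma^n .
\end{equation}
Here $\HH$ is the upper half plane, $\Gamma\subset\PGL_2(\mathbb R)^+$ is an
arithmetic lattice, and $\gamma$ commensurates $\Gamma$. The tower is
\emph{elliptic modular} if in addition $\Gamma$ and $\gamma$ lie in
$\PGL_2(\Z_{(p)})^+$ and $\Gamma$ contains a principal congruence subgroup of
$\PSL_2(\Z)$ of level prime to $p$.
\end{defi}

\begin{theorem}\label{thm:main}
Let $X_\bullet$ be a tame recursive tower with unbounded ramification over a
finite field $k$ of characteristic $p$.
\begin{enumerate}
\item One has $\lambda\le p-1$. In particular, if the tower is optimal over
$\F_{q^2}$, then $q=p$.
\item If the tower is optimal and $p$ is odd, then it is elliptic modular.
\end{enumerate}
\end{theorem}

The bound is attained by the towers $X_0(\ell^n)$. Neither hypothesis can be
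dropped from~(1), as the wild towers of~\cite{GS1} and the Shimura towers
of~\cite{E1} show. Since Kummer extensions are tame, we obtain the following
special case.

\begin{cor}
Let $p$ be odd and $p\nmid m$. An optimal recursive tower given by equations
$x_{i+1}^m=h(x_i)$, with $h$ a separable rational function, is elliptic
modular as soon as it has a totally ramified point.
\end{cor}

The proof also applies to some towers with bounded ramification. Call a tower
\emph{logarithmic} if $X_{\bar k}$ carries a rational pluridifferential
$\theta$, of weight $m$ prime to $p$, such that $f^*\theta=g^*\theta$ and the
differential $\theta^{1/m}$ is not exact.

\begin{theorem}\label{thm:log}
A tame logarithmic recursive tower satisfies $\lambda\le p-1$. If it is
optimal and $p$ is odd, then it is arithmetic.
\end{theorem}

We do not decide modularity over $\F_4$. We make no assertion about wild
towers, or about towers of bounded ramification that are not logarithmic.

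To our knowledge, Conjecture~\ref{conj} had previously been verified only for
explicitly given towers; see~\cite{E1,E2,LMS,HP2} and the
survey~\cite{Beelen}. Beelen and Bouw construct tame towers from a given
Fuchsian differential equation~\cite{BB}. Hallouin and Perret~\cite{HP1} and
Krishnamoorthy~\cite{K1} prove uniqueness of a finite invariant set of
unramified points, and Krishnamoorthy attaches an invariant pluridifferential
to such a set. He also lifts \'etale correspondences to characteristic zero
when they carry an invariant, versally deformed $p$-divisible
group~\cite{K2}. He then applies the theorem of Margulis, following
Mochizuki~\cite{M2}. We use Margulis's theorem in the same way, but we must
construct the lifting from the point count alone.

For this we use ideas of Ihara. The problem of lifting a curve together with
the union of the graph of Frobenius and its transpose is his, as are the role
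of a Cartier-invariant differential and the analysis of the first
infinitesimal step~\cite{I2,I3}. The passage from such a lifting to the
congruence subgroup property of $\SL_2(\Z[1/p])$ follows~\cite{I1}.
Mochizuki constructs related canonical liftings under an ordinariness
hypothesis~\cite{M1}, which is not available here. Our main new step is the
vanishing of all higher obstructions. They are invariant under the
correspondence and are killed by a Cartier operator. We show in
Propositions~\ref{prop:inj} and~\ref{prop:sym} that this operator is
injective on the relevant invariant classes.

\textbf{Organization.}
Section~\ref{sec:ram} passes from a tame tower to an \'etale correspondence.
Section~\ref{sec:inv} studies invariant differentials and proves the bound
$\lambda\le p-1$. Section~\ref{sec:lift} constructs the lifting, and
Section~\ref{sec:mod} completes the proofs of Theorems~\ref{thm:main}
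and~\ref{thm:log}.

\section{Ramification in recursive towers}\label{sec:ram}

In this section $X_\bullet$ is a tame recursive tower with $\lambda>0$. We do
not assume that its ramification locus is finite or that some point splits.
The first assertion below is due to Garcia and Stichtenoth~\cite{GS2}.

\begin{lemma}\label{lem:basic}
The maps $f$ and $g$ have the same degree $d\ge2$, and
$\chi=\lim(2\gen(X_n)-2)/d^n$ is finite and positive. Every $h\in\bar k(X)$
with $f^*h=g^*h$ is constant.
\end{lemma}

\begin{proof}
Projecting to either end gives $\#X_n(k)=O(\min(\deg f,\deg g)^n)$. By
Riemann--Hurwitz, $\gen(X_n)$ grows at least like $\max(\deg f,\deg g)^n$.
Since $\lambda>0$, the degrees agree and $\gen(X_n)=O(d^n)$. The sequence
defining $\chi$ is nondecreasing and eventually positive. If $h$ were
nonconstant, every $\bar k(X_n)$ would be generated by conjugates of
$\bar k(X)$ over $\bar k(h)$, and the degrees $d^n$ would be bounded.
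\end{proof}

An \emph{extension} of a point $P$ of $X_n$ is a point of some $X_{a+n+b}$
that maps to $P$ on forgetting the first $a$ and the last $b$ coordinates.

\begin{lemma}\label{lem:orbifold}
There is a function $e\colon X(\bar k)\to\{1,2,\dots,\infty\}$, equal to $1$
outside a finite set, with the following property. If $P\in X_n(\bar k)$ and
$x=\pr_i(P)$, then $\pr_i$ is tame at $P$, its ramification index divides
$e(x)$ when $e(x)<\infty$, and $e(x)$ is the supremum of the indices over $x$
of the extensions of $P$. Moreover
\begin{equation}\label{eq:chi}
 \chi=2\gen(X)-2+\sum_x\bigl(1-1/e(x)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $L_x$ be the completion of $\bar k(X)$ at $x$. For a finite separable
extension $E/L_x$ of degree $e(E)$ and different exponent $\mathfrak d$, write
\[
 \delta(E)=\mathfrak d/e(E)=\bigl(1-1/e(E)\bigr)+w(E).
\]
Both summands are nondecreasing in $E$, and $w(E)\ge0$ vanishes exactly when
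$E$ is tame. For infinite extensions define $e,w,\delta$ by taking suprema.

Let $F^+$ be the union of the fields $\bar k(X_n)$ regarded as extensions of
$\bar k(X)$ through $\pr_0$. Let $F^-$ be their union when they are regarded
as extensions through $\pr_n$. Choose embeddings of $F^+$ and $F^-$ into
$L_x^{\mathrm{sep}}$ over $\bar k(X)$, independently and uniformly at random.
Let $E^+$ and $E^-$ be the fields they generate over $L_x$, and put
$E=E^+E^-$. The pair of embeddings gives, for each $n$, a uniformly random
embedding of $\bar k(X_{2n})$ over its middle coordinate. Apply
Riemann--Hurwitz to the first, last and middle projections of $X_{2n}$, all
of degree $d^{2n}$. Monotone convergence gives
\[
 \chi-(2\gen(X)-2)=\sum_x\mathbb E\,\delta(E^+)
 =\sum_x\mathbb E\,\delta(E^-)=\sum_x\mathbb E\,\delta(E).
\]
These sums are finite and $E^\pm\subset E$. Hence almost surely
$e(E^+)=e(E)=e(E^-)$ and $w(E)=w(E^+)=0$. Two independent random variables
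that agree almost surely are almost surely constant; call the constant
$e(x)$. This proves~\eqref{eq:chi}, which forces $e(x)=1$ for almost all $x$.
The other assertions follow because each embedding of a finite level has
positive probability.
\end{proof}

For $z\in X_1(\bar k)$, let $e(z)$ be the supremum of the indices over $z$ of
its extensions. If $e_f,e_g$ denote ramification indices, the lemma gives
\begin{equation}\label{eq:orb}
 e(f(z))=e_f(z)\,e(z),\qquad e(g(z))=e_g(z)\,e(z).
\end{equation}
Thus the finite set $D_X=\{e=\infty\}$ satisfies $f^{-1}D_X=g^{-1}D_X$. It is
nonempty if the ramification is unbounded. Regard each $z$ as an edge from
$f(z)$ to $g(z)$. Let $S_X$ be the set of $x\in X(k)\setminus D_X$ from which
only $k$-rational points can be reached, and put $\nu=\sum_{x\in S_X}1/e(x)$.

\begin{lemma}\label{lem:split}
One has $f^{-1}S_X=g^{-1}S_X$ and $\lambda\le2\nu/\chi$. Suppose that equality
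holds. Then for $x\in S_X$ the completion of $k(X)$ at $x$ has a totally
ramified Galois extension $E_x$ of degree $e(x)$ with the following property.
For every closed point $P$ of $X_n$ with $\pr_i(P)=x$, the completion at $P$
embeds in $E_x$, and the completion at some extension of $P$ is isomorphic
to $E_x$.
\end{lemma}

\begin{proof}
By definition $f^{-1}S_X\subset g^{-1}S_X$. By~\eqref{eq:orb}, the sum of
$1/e(z)$ over either set is $d\nu$, so the sets are equal.

For $x\in X(k)$, form the random fields $E^\pm$ and $E$ as before, but over
the completion of $k(X)$. Counting points of $X_{2n}$ over the middle
coordinate gives
\[
 \lim_n\frac{\#X_{2n}(k)}{d^{2n}}
 =\sum_{x\in X(k)}\frac{\operatorname{Prob}(E\text{ has residue field }k)}{e(x)}.
\]
The embedding of $F^+$ determines a random walk from $x$, in which an edge $z$
has probability $e_f(z)/d$. A walk starting outside $S_X\cup D_X$ never enters
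this set. From each of the finitely many rational points outside it, the walk
can reach a nonrational point, so it almost surely does. Thus only
$x\in S_X$ contribute, and $\lambda\le 2\nu/\chi$.

In the case of equality, $E$ is almost surely totally ramified of degree
$e(x)$, so $E^+=E=E^-$. By independence this field is almost surely a fixed
field $E_x$. It is Galois because the distribution of $E$ is Galois
invariant. We conclude as in Lemma~\ref{lem:orbifold}.
\end{proof}

Choose $N$ such that the middle projection $X_{2N}\to X$ attains the index
$e(x)$ over every $x\notin D_X$. Let $Y\to X_{\bar k}$ be its Galois closure,
with group $G$. Let $Y_n$ be the normalization of
$X_n\times_{X^{n+1}}Y^{n+1}$. It may be disconnected, and
$Y_n/G^{n+1}=X_{n,\bar k}$. Let $D,S\subset Y$ be the preimages of $D_X,S_X$.

\begin{prop}\label{prop:cover}
The projections $Y_n\to Y$ are tame, and \'etale outside $D$. A rational
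function on $Y$ whose two pullbacks to $Y_1$ agree is constant. One has
\[
 \lambda\le 2|S|/\deg\Omega^1_Y(D).
\]
If equality holds, then the curves $Y_n$, their projections and their group
actions are defined over $k$, and all their points over $S_X$ are
$k$-rational.
\end{prop}

\begin{proof}
The cover $Y\to X$ is tame, with index $e(x)$ over each $x\notin D_X$. The
first assertion follows from Lemma~\ref{lem:orbifold} and Abhyankar's lemma.
A function as in the second assertion is $G$-invariant, as one sees from the
action of $G\times1$ on $Y_1$. So Lemma~\ref{lem:basic} applies. The
inequality follows from $|S|=|G|\nu$ and $\deg\Omega^1_Y(D)=|G|\chi$.

In the case of equality, take the Galois closure over $k$. Its completions
over $x\in S_X$ equal $E_x$. Hence it has rational points and is a model of
$Y$. A point of $X_n$ with coordinates $x_i\in S_X$ has an extension whose
completion is isomorphic to $E_{x_i}$ over the $i$-th coordinate, for all $i$
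at once. Since each $E_{x_i}$ is Galois, this field contains the completion
of $Y_n$ at every point above the given one. Those points are therefore
rational.
\end{proof}

\section{Invariant differentials and polar parts}\label{sec:inv}

\begin{Assumption}\label{assumption}
We keep $Y,D,S$ as in Proposition~\ref{prop:cover}. We put $Z=Y_1$ and write
again $f,g\colon Z\to Y$ for its projections. Put $K=\Omega^1_Y(D)$ and
$T=K^{-1}$. Then $\deg K>0$ and $S\ne\emptyset$. The two preimages in $Z$ of
$D$, and of $S$, agree. We use the letters $D,S,K,T$ on $Z$ as well, so that
$f^*K=K=g^*K$. An object on $Y$ is \emph{invariant} if its two pullbacks to
$Z$ agree. Invariant rational functions are constant.
\end{Assumption}

\subsection{The invariant differential}
We work first over $\bar k$. Let $\Car$ be the Cartier operator. For a
rational section of $K^{1-p}$ put
\[
 \Car(h\,dx^{1-p})=\Car(h\,dx)/dx.
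\]
This function does not depend on the separating function $x$. Part~(1) of the
next lemma, and the existence of an invariant pluridifferential, follow the
arguments of~\cite[\S\S8--9]{K1}.

\begin{lemma}\label{lem:eta}
\leavevmode
\begin{enumerate}
\item Every invariant function on the finite set $S$ is constant.
\item Suppose that $D\neq\emptyset$ or that the tower is logarithmic. Then
$K^{1-p}$ has an invariant rational section $\eta$ with $\Car\eta=1$ and
divisor $-jS$, for an integer $j\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Line bundles of degree zero on $Y$ are torsion. Also, two sections on $Z$ with
the same divisor differ by a root of unity on each component. Let $S'$ be a
nonempty level set of an invariant function on $S$. Then a multiple of
$|S|S'-|S'|S$ is the divisor of an invariant rational function, so $S'=S$.
This proves~(1).

In the same way, some positive power of $K$ has an invariant section whose
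divisor is a positive multiple of $S$. Any two nonzero invariant
pluridifferentials have proportional powers, so all of them have divisors of
this form. Let $\theta=h\,dx^m$ be one of least weight $m\geq1$. If $p\mid m$,
then $dh/h$ is independent of $x$ and invariant. It vanishes by minimality,
and then $\theta$ has an invariant $p$-th root, a contradiction. Hence
$p\nmid m$.

Put $\omega=\theta^{1/m}$ and $c=\Car\omega/\omega$. The function $c^m$ is
independent of the chosen root, so it is an invariant rational function on
$Y$. Thus $c$ is constant. If the tower is logarithmic, then $c\ne0$. The same
holds if $D\neq\emptyset$, since $\omega$ has simple poles over $D$ and so is
not exact. Rescale so that $\Car\omega=\omega$. A constant multiple
$\zeta\omega$ has the same property only if $\zeta\in\F_p$. Therefore
$\eta=\omega^{1-p}$ is rational on $Y$ and invariant, and $\Car\eta=1$. Its
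divisor is $-jS$ with $j\ge1$. If $j=1$, then $\Car\eta$ would have poles
along $S$.
\end{proof}

\begin{proof}[Proof of the bounds in Theorems~\ref{thm:main} and~\ref{thm:log}]
We may assume $\lambda>0$. Since $j|S|=(p-1)\deg K$,
Proposition~\ref{prop:cover} gives
\begin{equation}\label{eq:bound}
 \lambda\le 2|S|/\deg K=2(p-1)/j\le p-1.
\end{equation}
For an optimal tower over $\F_{q^2}$ this forces $q=p$.
\end{proof}

\begin{Assumption}\label{assumption2}
From now on $p$ is odd, the tower is optimal, and the hypothesis of
Lemma~\ref{lem:eta}(2) holds. Then $k=\F_{p^2}$, and equality holds
throughout~\eqref{eq:bound}. We use the models over $k$ given by
Proposition~\ref{prop:cover}. The section $\eta$ is determined by its divisor
$-2S$ and the condition $\Car\eta=1$, so it is defined over $k$.
\end{Assumption}

\subsection{Invariant cohomology}
Each sheaf $\mathcal F$ below is defined on both $Y$ and $Z$, with pullback
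maps along $f$ and $g$. Let $\Hi^i(\mathcal F)$ be the cohomology of the fibre
of
\[
 f^*-g^*\colon\mathrm R\Gamma(Y,\mathcal F)\to\mathrm R\Gamma(Z,\mathcal F)
\]
for the Zariski topology. Then $\Hi^0$ consists of the invariant sections.
The group $\Hi^1$ classifies \emph{invariant torsors}, that is, torsors on $Y$
with an isomorphism between the two induced torsors on $Z$. Such a torsor has
class zero exactly when it has an invariant section. Short exact sequences
give long exact sequences. The group $\Hi^1(\OO)$ is finite, and
$\Hi^0(\OO)=\Hi^0(\OO(S))=k$.

\begin{lemma}\label{lem:polar}
One has $\Hi^0(\OO(S)/\OO)=0$. No invariant section of $T^p(S)/T^p(-S)$ has a
pole at every point of $S$.
\end{lemma}

\begin{proof}
Let $I\to Y$ be the smooth, possibly disconnected, cover obtained by adjoining
$\omega$ with $\omega^{1-p}=\eta$. Since $\eta$ is invariant, the same cover
of $Z$ is a correspondence on $I$. An invariant rational function on $I$ has
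an invariant characteristic polynomial over $k(Y)$, so it is regular. Let
$\mathcal M$ be the sheaf of rational functions on $I$. It follows that
$\Hi^0(\mathcal M/\OO_I)$ injects into the finite group $\Hi^1(\OO_I)$. The
iterated $p$-th powers of a nonzero polar part are all distinct. Hence no
nonzero polar part on $I$ is invariant. This gives the first assertion.

Let $v$ be a section as in the second assertion, and let $x$ be a uniformizer
at a point of $S$. Then $v$ is defined up to a factor $1+O(x^2)$. With orders
measured in terms of $x$, the function $(v\omega^p)^{-1}$ on $I$ has a pole of
order
\[
 \frac{2p}{p-1}-1=\frac{p+1}{p-1}\le2.
\]
Its polar part is therefore well defined, nonzero and invariant, a
contradiction.
\end{proof}

The $p$-th power map embeds $T$ in $T^p$ as a sheaf of abelian groups. Put
\[
 \QQ_1=T^p(S)/T,\qquad \QQ_2=T^p(2S)/T,\qquad U(\xi)=\Car(\xi\eta).
\]
Thus $U(a^p\xi)=aU(\xi)$ and $U(a^p)=a$. Let $\nabla$ be the canonical
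connection on $T^p$, given by $\nabla(v\,\partial_x^{\otimes p})=v'dx^{1-p}$.
The map $v\mapsto\nabla v/\eta$ gives exact sequences on $Y$ and on $Z$:
\begin{align}
 0\to\QQ_1\to\OO&\xrightarrow{\ U\ }\OO(S)\to0,\label{eq:Q1}\\
 0\to\QQ_2\to\OO(S)&\xrightarrow{\ U\ }\OO(S)\to0.\label{eq:Q2}
\end{align}
Indeed, $\Car$ preserves logarithmic forms, and it takes a pole of order at
most $3\le p$ to a pole of order at most one. The image of $U$ on $\OO$ is a
submodule containing $1$ and, at a point of $S$ with uniformizer $x$, the
function $U(x)$, which has a simple pole. So $U$ is surjective. Finally, a
form killed by $\Car$ has a rational primitive. After subtracting a $p$-th
power locally, the primitive has the required order.

\begin{prop}\label{prop:inj}
Frobenius $F$ is bijective on $\Hi^1(\OO)$. The map
$U\colon\Hi^1(\OO)\to\Hi^1(\OO(S))$ is injective, and $\Hi^1(\QQ_1)=0$.
\end{prop}

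\begin{proof}
The natural map $\iota\colon\Hi^1(\OO)\to\Hi^1(\OO(S))$ is injective by
Lemma~\ref{lem:polar}, and $UF=\iota$. Hence $F$ is injective on a finite
group, so it is bijective, and $U=\iota F^{-1}$. Since $U$ is bijective on
invariant sections, \eqref{eq:Q1} gives the last assertion.
\end{proof}

\section{Liftings of Frobenius}\label{sec:lift}

Write $W=W(k)$ and $W_n=W/p^n$, and let $\sigma$ be the Frobenius automorphism
of $W$. Since $k=\F_{p^2}$, we have $\sigma^2=1$.

\subsection{Local congruence relations}
A \emph{node of level $n$} is a principal ideal $P\subset W_n[[x,y]]$ whose
reduction modulo $p$ is generated by $(y-x^p)(x-y^p)$. Let $\tau$ be the
$\sigma$-semilinear involution exchanging $x$ and $y$. A node is
\emph{symmetric} if $\tau P=P$. Put $\varpi=x-x^{p^2}$.

\begin{lemma}\label{lem:node}
A node $P$ has a unique generator
\[
 (y-A(x))(x-B(y))-\pi
\]
with $A\equiv x^p$ and $B\equiv y^p$ modulo $p$, and $\pi\in pW_n$. There is a
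unique series $\varphi_P\in W_n((x))$ lifting $x^p$ such that $P$ vanishes at
$y=\varphi_P$. Moreover, for $n\ge1$:
\begin{enumerate}
\item If the triples $(A,B,\pi)$ of two nodes of level $n+1$ differ by
$p^n(\alpha,\beta,\kappa)$, then their series differ by
$p^n(\alpha+\kappa/\varpi)$.
\item If the triples of two nodes of level $n+2$ differ by
$(p^{n+1}\alpha,p^n\beta,p^{n+1}\kappa)$, then their series differ by
\[
 p^{n+1}\Bigl(\alpha+\frac{\kappa}{\varpi}
 +\frac{\pi}{p}\cdot\frac{\beta(x^p)}{\varpi^2}\Bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The elements $u_1=y-x^p$ and $u_2=x-y^p$ are coordinates on $k[[x,y]]$, and
\[
 k[[x,y]]/(u_1u_2)=k\oplus u_2\,k[[x]]\oplus u_1\,k[[y]].
\]
This gives the normal form and its uniqueness by induction on the level. The
series $\varphi_P$ is the fixed point of the $p$-adic contraction
$\varphi\mapsto A+\pi/(x-B(\varphi))$. Expanding this expression gives (1)
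and~(2). In~(2) the terms quadratic in $\beta$ are divisible by $p^{2n+1}$,
and so vanish.
\end{proof}

We call $\varphi_P$ the \emph{branch} of $P$. We regard it as the continuous
$\sigma$-semilinear endomorphism of $W_n((x))$ that sends $x$ to $\varphi_P$.
Nodes, their branches and $\tau$ are then compatible with every change of
coordinates $x\mapsto c(x)$, $y\mapsto c^\sigma(y)$. The triple of $\tau P$ is
$(B^\sigma,A^\sigma,\pi^\sigma)$. By~(1) and induction, a symmetric node is
determined by its branch.

\subsection{Kronecker liftings}
A \emph{lifting of level $n$} of an open subset $V\subset Y$ consists of a
smooth lift of $(V,D\cap V)$ over $W_n$, and a $\sigma$-semilinear lift
$\varphi$ of the $p$-th power map over $V\setminus S$. We require
$\varphi(t)=t^p\cdot(\text{unit})$ for local equations $t$ of the lifted
divisor. At each $s\in S\cap V$, the map $\varphi$ induces a continuous
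endomorphism of $W_n((x))$, where $x$ is a local coordinate.

\begin{defi}
A lifting of level $n$ is \emph{Kronecker} if at each $s\in S$ the map
$\varphi$ is the branch of a symmetric node $P_s$. An extension of a Kronecker
lifting to a higher level is \emph{admissible} if at each $s$ its Frobenius is
the branch of some node lifting $P_s$, not necessarily symmetric.
\end{defi}

The curve $Y$ itself is a Kronecker lifting of level one. The same definitions
apply to any \emph{split cover} of $Y$. By this we mean a finite tame cover,
\'etale outside $D$, whose points over $S$ are rational. Such a cover lifts
uniquely once $(Y,D)$ has been lifted~\cite{GM}, and $\varphi$ extends
uniquely to it. In a local chart $u^e=t$ the extension is
$\varphi(u)=u^p(\varphi(t)/t^p)^{1/e}$. Thus Kronecker liftings and admissible
extensions pull back to split covers.

\begin{lemma}\label{lem:adm}
A split cover has at most one Kronecker lifting of each level, up to unique
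isomorphism. A Kronecker lifting of $Y$ of level $n$ has a unique admissible
extension to level $n+1$, and the two pullbacks of this extension to $Z$ are
isomorphic.
\end{lemma}

\begin{proof}
Consider the admissible extensions to level $n+1$ over small open subsets of a
split cover $Y'$. The curve and divisor lift, uniquely up to an automorphism
given by a section $\xi$ of $T$. The lifts of $\varphi$ form a torsor under
$T^p$ away from $S$. By Lemma~\ref{lem:node}(1), admissibility at $s$
prescribes exactly the terms of pole order greater than one. So admissible
lifts of $\varphi$ exist locally and form a torsor under $T^p(S)$. Since
$d\varphi\equiv0$ modulo $p$, the automorphism $\xi$ changes $\varphi$ by
$p^n\xi^p$. Hence admissible extensions have no automorphisms, and their
isomorphism classes form a torsor under $\QQ_1$.

By~\eqref{eq:Q1} on $Y'$, a global section of $\QQ_1$ is a locally constant
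function killed by $U$, so it is zero. This proves the uniqueness assertions,
by induction on $n$. In particular the two pullbacks to $Z$ of a Kronecker
lifting of $Y$ agree. Its torsor of admissible extensions is therefore an
invariant torsor. It has an invariant section by Proposition~\ref{prop:inj}.
\end{proof}

It remains to prove that the admissible extension is again Kronecker. We
detect a failure of symmetry one level higher, by comparison with a class
constructed modulo $p^2$.

\subsection{A class fixed by the Cartier operator}
Consider the admissible extension of $Y$ to level two. In a coordinate $x$ at
$s\in S$, write
\[
 \varphi(x)=x^p+pv,\qquad v\in x^{-1}k[[x]].
\]
The divided differential $d\varphi/p=(x^{p-1}+v')\,dx^{1-p}$ is a global
section of $K^{1-p}(2S)$, and $\Car$ sends it to $1$. Hence
\begin{equation}\label{eq:h}
 \eta=h\,dx^{1-p},\qquad h=x^{p-1}+v'.
\end{equation}
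In particular $v$ has a pole, that is, $\pi/p$ is a unit.

The section $v\,\partial_x^{\otimes p}$ is the divided difference between
$\varphi$ and the regular Frobenius lift $x\mapsto x^p$. Its polar part is
therefore independent of $x$, and it is invariant. Let $\EE$ be the sheaf of
sections of $T^p(S)/T^p(-S)$ with this polar part. It is an invariant torsor
under $T^p|_S$, and it is nontrivial by Lemma~\ref{lem:polar}.

Say that an invariant torsor under $\OO(S)/\OO$ is \emph{of type $\EE$} if it
has a bijection to $\EE$, compatible with the two pullbacks, which is affine
and $\sigma$-semilinear over each point of $S$. The class of such a torsor is
nonzero. Two such classes are proportional over $k$, since an invariant linear
automorphism of $\OO(S)/\OO$ is a scalar by Lemma~\ref{lem:eta}(1). Write
$\res\colon\Hi^1(\OO(S))\to\Hi^1(\OO(S)/\OO)$ for the natural map.

\begin{lemma}\label{lem:class}
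There is a class $b\in\Hi^1(\OO(S))$ such that $Ub=b$ and $\res b$ is of type
$\EE$.
\end{lemma}

\begin{proof}
On the lifting of level two, let $\mathcal B$ be the sheaf of lifts
$\tilde\eta$ of $\eta$ that are regular outside $S$ and have the form
$(\text{unit})\cdot x^{-2}dx^{1-p}$ at each $s\in S$, for some coordinate $x$.
Since $(x-pc)^{-2}=x^{-2}(1+2pc/x)$, the rule
$\tilde\eta\mapsto(1+p\xi)\tilde\eta$ makes $\mathcal B$ an invariant torsor
under $\OO(S)$. Let $b$ be its class.

A section $\tilde\eta$ determines the ideal $(x)$. Two regular Frobenius lifts
preserving this ideal differ by a section of $T^p(-S)$. So $\tilde\eta$
determines $v\,\partial_x^{\otimes p}$ as a section of $\EE$. Replacing $x$ by
$x-pc$ replaces $v$ by $v-c^p$. Thus $\res b$ is of type $\EE$.

Locally outside $S$, extend the lifting to level three in any way, with
Frobenius $\tilde\varphi$. Then $\tilde\varphi^*/p$ acts semilinearly on $K$
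modulo $p^2$ and takes generators to generators. It induces a map $\varphi_1$
on $K^{1-p}$, which fixes $\eta$ modulo $p$ by~\eqref{eq:h}. Define a regular
function $r$ by
\[
 \varphi_1(\tilde\eta)=(1+pr)\,\tilde\eta .
\]
Changing $\tilde\varphi$ by $p^2w$ changes $r$ by $\nabla w/\eta$, which is
killed by $U$. So $U(r)$ depends only on $\tilde\eta$. Replacing $\tilde\eta$
by $(1+p\xi)\tilde\eta$ changes $r$ by $\xi^p-\xi$, and hence changes $U(r)$
by $\xi-U\xi$.

We claim that $U(r)$ has at most a simple pole at $s$. By the preceding
remarks we may check this in the completion, with any convenient choices.
Lift $v$ to $\tilde v\in x^{-1}W_2[[x]]$, and take
\[
 \tilde\varphi(x)=x^p+p\tilde v,\qquad \tilde h=x^{p-1}+\tilde v',\qquad
 \tilde\eta=\tilde h\,dx^{1-p}.
\]
Then $1+pr=\tilde h^\sigma(x^p+p\tilde v)/\tilde h^p$. Since $x^2\tilde h$ is
a unit, Taylor expansion gives $r=r_0+v\,(h'/h)^p$ with $r_0\in k[[x]]$. Hence
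$U(r)=U(r_0)+(h'/h)\,U(v)$. The form $v\,dv$ is exact because $p$ is odd, so
\[
 U(v)=\Car(vx^{p-1}dx+v\,dv)/dx=\Car(vx^{p-1}dx)/dx
\]
is regular. This proves the claim.

The map $\tilde\eta\mapsto U(r)$ is thus an invariant trivialization of the
pushout of $\mathcal B$ along $1-U\colon\OO(S)\to\OO(S)$. Therefore $Ub=b$.
\end{proof}

\subsection{Symmetry of the admissible extension}

\begin{prop}\label{prop:sym}
The admissible extension of a Kronecker lifting of $Y$ from level $n$ to level
$n+1$ is Kronecker. Hence $Y$ has compatible Kronecker liftings of all levels.
\end{prop}

\begin{proof}
Let $\varphi$ be the Frobenius of the extension. At $s\in S$, consider the
nodes $P$ of level $n+1$ that lift $P_s$ and have branch $\varphi$. By
Lemma~\ref{lem:node}(1) they all have the same $A$ and $\pi$, while $B$ is an
arbitrary series congruent to $A^\sigma$ modulo $p^n$. Put
$\kappa=(\pi^\sigma-\pi)/p^n\in k$. It suffices to show that $\kappa=0$, for
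then the choice $B=A^\sigma$ is symmetric. Again by Lemma~\ref{lem:node}(1),
\begin{equation}\label{eq:Delta}
 \Delta(P):=\frac{\varphi_{\tau P}-\varphi}{p^n}
 =\Bigl(\frac{B^\sigma(x)-A(x)}{p^n}+\frac{\kappa}{\varpi}\Bigr)\partial_x^{\otimes p}.
\end{equation}
This formal section of $T^p(S)$ does not depend on the coordinate. Its polar
part does not depend on $P$, and so is invariant. By Lemma~\ref{lem:eta}(1),
that polar part is a constant $\epsilon\in k$ times the polar part defining
$\EE$. Suppose that $\epsilon\ne0$.

Let $\mathcal P$ be the sheaf of isomorphism classes of liftings of level
$n+2$ that extend the given lifting of level $n+1$ and are admissible
extensions of the lifting of level $n$. We use Lemma~\ref{lem:node}(2), in
which $\pi/p$ is a unit. The argument of Lemma~\ref{lem:adm} then shows that
$\mathcal P$ is an invariant torsor under $\QQ_2$. Let $z\in\Hi^1(\OO(S))$ be
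the image of its class under~\eqref{eq:Q2}. Then $Uz=0$.

Given a section of $\mathcal P$ near $s$, choose a node of level $n+2$ that
witnesses its admissibility, and let $P$ be its reduction to level $n+1$.
Suppose that $B$ is changed by $p^n\beta$. By Lemma~\ref{lem:node}(2), the
coefficient of $p^{n+1}x^{-2}$ in the branch changes by $(\pi/p)\beta(0)$.
The allowed changes of $A$ and $\pi$ do not affect this coefficient.
By~\eqref{eq:Delta}, the constant term of $\Delta(P)$ changes by
$\beta(0)^\sigma$. Consequently $\epsilon^{-1}\Delta(P)$ is a well-defined
section of $\EE$, and we obtain a semilinear affine bijection
$\mathcal P/\QQ_1\to\EE$. It is compatible with pullback. Since
$\nabla/\eta$ identifies $\QQ_2/\QQ_1$ with $\OO(S)/\OO$, the class $\res z$
is of type $\EE$.

Thus $\res z=c\res b$ with $c\in k^\times$. By Proposition~\ref{prop:inj} we
can write $z-cb=\iota F\xi$ with $\xi\in\Hi^1(\OO)$. Applying $U$ gives
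\[
 -c^{1/p}\,b=\iota\xi .
\]
Hence $\res b=0$, contradicting Lemma~\ref{lem:class}.
\end{proof}

\section{Modularity of optimal towers}\label{sec:mod}

By Proposition~\ref{prop:sym} and Lemma~\ref{lem:adm}, each split cover of $Y$
has a unique compatible system of Kronecker liftings. Grothendieck's existence
theorem~\cite[\S5]{EGA} algebraizes it to a smooth projective curve over $W$
with an \'etale divisor $\mathcal D$. We write $\mathcal Y$ and $\mathcal Y_n$
for the curves obtained from $Y$ and $Y_n$.

We use two classical results.
\begin{itemize}
\item A lattice in $\PGL_2(\mathbb R)^+$ that has infinite index in its
commensurator is arithmetic~\cite[Chapter~IX]{Margulis}. If it is not
cocompact, then after conjugation it is commensurable with $\PSL_2(\Z)$, and
its commensurator is $\PGL_2(\Q)^+$.
\item For $N\ge1$, the upper and lower unipotent matrices with off-diagonal
entry in $N\Z[1/p]$ generate a subgroup of finite index in
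$\SL_2(\Z[1/p])$~\cite{Vaserstein,Liehl}. Every subgroup of finite index
contains a principal congruence subgroup~\cite{Mennicke}.
\end{itemize}

\begin{prop}\label{prop:arith}
Under Assumptions~\ref{assumption} and~\ref{assumption2}, the tower is
arithmetic.
\end{prop}

\begin{proof}
By uniqueness of Kronecker liftings, the maps between the $Y_n$ that forget
end coordinates lift compatibly to the $\mathcal Y_n$, and so do the actions
of $G^{n+1}$. The lifted maps are \'etale outside $\mathcal D$. The
stabilizers of points of $Y_n$ have order prime to $p$. Hence
$\mathcal X_n=\mathcal Y_n/G^{n+1}$ is a smooth projective lift of $X_n$. In
particular its geometric generic fibre is connected.

Fix $W\subset\C$ and consider the connected orbifolds
\[
 \mathfrak X_n=[(\mathcal Y_n\setminus\mathcal D)(\C)/G^{n+1}].
\]
Since $\deg K>0$, we have $\mathfrak X_0=[\Gamma\backslash\HH]$ for a lattice
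$\Gamma$. The two maps $\mathfrak X_1\to\mathfrak X_0$ are finite orbifold
coverings. So $\mathfrak X_1=[\Gamma_1\backslash\HH]$, with the two maps
induced by the identity and an element $\gamma$, where
$\Gamma_1\subset\Gamma\cap\gamma^{-1}\Gamma\gamma$. The map
$\mathcal X_1\to\mathcal X_0\times\mathcal X_0$ is generically a closed
immersion on the special fibre. By Nakayama's lemma the same holds on the
generic fibre, so $\Gamma_1=\Gamma\cap\gamma^{-1}\Gamma\gamma$.

Outside $\mathcal D$, the curve $\mathcal Y_n$ is the $n$-fold fibre product
of $\mathcal Y_1$ over $\mathcal Y$. Indeed, the natural map between these
finite \'etale covers is an isomorphism modulo $p$. Thus $\mathfrak X_n$ is
the $n$-fold fibre product of $\mathfrak X_1$ over $\mathfrak X_0$. Being
connected, it equals $[\Gamma_n\backslash\HH]$ with $\Gamma_n$ as
in~\eqref{eq:Gamma-n}.

Finally, $[\Gamma:\Gamma_n]=d^n$ is unbounded. If $\Gamma$ had finite index in
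its commensurator, all $\Gamma_n$ would contain a fixed subgroup of finite
index, namely the normal core of $\Gamma$. So $\Gamma$ is arithmetic.
\end{proof}

This completes the proof of Theorem~\ref{thm:log}. Assume now that
$D\ne\emptyset$. Then $\Gamma$ is not cocompact, and we may take it
commensurable with $\PSL_2(\Z)$. It remains to exclude noncongruence groups.
Let $\mathfrak T$ be the geometric realization of the Bruhat--Tits tree of
$\PGL_2(\Q_p)$.

\begin{lemma}\label{lem:cong}
Let $\mathcal V$ be the lift of a connected split cover $V$ of $Y$, and write
$(\mathcal V\setminus\mathcal D)(\C)=\Gamma'\backslash\HH$ with
$\Gamma'\subset\Gamma$. Then $\Gamma'$ fixes exactly one point of
$\mathfrak T$, and this point is a vertex. If it is the standard vertex, then
$\Gamma'$ contains a principal congruence subgroup of level prime to $p$.
\end{lemma}

\begin{proof}
\textbf{A correspondence of degree $p+1$.}
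Let $V^\circ$ be the complement of $S$ in $\mathcal V\otimes W_n$. The lift
$\varphi$ defines a $W_n$-morphism $\Phi\colon V^\circ\to(V^\circ)^\sigma$ of
degree $p$. Map $V^\circ\sqcup(V^\circ)^\sigma$ to $\mathcal V$ by
$(\mathrm{id},\Phi^\sigma)$, and to $\mathcal V^\sigma$ by
$(\Phi,\mathrm{id})$.

At $s\in S$ the ring $W_n[[x,y]]/P_s$ is free of rank $p+1$ over $W_n[[x]]$.
Since $P_s$ is symmetric, its branch and the conjugate branch define a map
\[
 (W_n[[x,y]]/P_s)[1/x]\to W_n((x))\times W_n((y)).
\]
This is an isomorphism, because both sides are flat over $W_n$ and it is one
modulo $p$. Formal gluing~\cite{BL} and algebraization therefore give a
projective flat $W$-curve $\mathcal R$ with finite maps of degree $p+1$ to
$\mathcal V$ and to $\mathcal V^\sigma$. Its special fibre consists of two
copies of $V$ crossing at $S$. Its generic fibre is smooth and geometrically
connected, since the local equations at the crossings are $u_1u_2=\pi$ with
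$\pi\neq0$.

The two preimages of the cusps $\mathcal D$ in $\mathcal R(\C)$ coincide.
Under either map, each cusp has two preimages, with indices $1$ and $p$. A
point with index $1$ for one map has index $p$ for the other. Moreover
\[
 2\gen(\mathcal R_\C)-2+2|D|=2\deg K+2|S|=(p+1)\deg K,
\]
where $D,S,K$ are taken on $V$. By Riemann--Hurwitz both maps are unramified
outside the cusps. We obtain groups $\Gamma''$ and
$\Theta\subset\Gamma'\cap\Gamma''$ uniformizing $\mathcal V^\sigma$ and
$\mathcal R$ with their cusps removed. The group $\Theta$ has index $p+1$ in
both $\Gamma'$ and $\Gamma''$. Put
$\Lambda=\langle\Gamma',\Gamma''\rangle\subset\PGL_2(\Q)^+$.

A primitive parabolic element of $\Gamma'$ acts on $\Gamma'/\Theta$ as a
$p$-cycle with one fixed point. The action of $\Gamma'$ is thus doubly
transitive, and $\Theta$ is a maximal subgroup. The indices at the cusps also
show that this element is conjugate in $\Gamma'$ to the $p$-th power of a
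primitive parabolic element of $\Gamma''$. The same statements hold with
$\Gamma'$ and $\Gamma''$ exchanged. By iteration, every parabolic element of
$\Gamma'$ has a parabolic $p^m$-th root in $\Lambda$ for every $m$. Applying
this at $0$ and $\infty$, we see that $\Lambda$ contains the upper and lower
unipotent matrices with entry in $N\Z[1/p]$, for some $N$. Hence $\Lambda$
contains the image of a principal congruence subgroup of $\SL_2(\Z[1/p])$, of
some level $M$ prime to $p$.

\textbf{The action on the tree.}
The groups $\Gamma'$ and $\Gamma''$ are bounded in $\PGL_2(\Q_p)$, while
$\Lambda$ is not. Their fixed sets in $\mathfrak T$ are therefore nonempty
disjoint closed subtrees. Let $[v',v'']$ be the shortest segment joining them.
It is fixed by $\Theta$, but its direction at $v'$ is not fixed by $\Gamma'$.
By maximality, the stabilizer of this direction in $\Gamma'$ is $\Theta$. So
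$v'$ is a vertex, and $\Gamma'$ permutes its $p+1$ edges transitively. In
particular $v'$ is the only fixed point of $\Gamma'$. The same holds for
$\Gamma''$ and $v''$.

Suppose that the segment contains a vertex at distance two from $v'$. Its
$\Gamma'$-orbit has $p+1$ elements. Choose a parabolic element of $\Gamma'$
that moves the first edge of the segment. In a suitable basis of the lattice
$v'$ it is $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. The
orbit of that vertex under this element then has $p^2>p+1$ elements, a
contradiction. So $v'$ and $v''$ are adjacent.

The natural map from the Bass--Serre tree of $\Gamma'*_\Theta\Gamma''$ to
$\mathfrak T$ is now locally bijective, hence bijective. Thus the stabilizer
of $v'$ in $\Lambda$ is exactly $\Gamma'$. If $v'$ is the standard vertex,
this stabilizer contains the principal congruence subgroup of level $M$ of
$\PSL_2(\Z)$.
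\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part~(1) is~\eqref{eq:bound}. For~(2), the tower is arithmetic by
Proposition~\ref{prop:arith}, with $\Gamma$ and $\gamma$ in $\PGL_2(\Q)^+$.
Let $\Gamma'$ be the normal subgroup of $\Gamma$ uniformizing
$\mathcal Y\setminus\mathcal D$. After conjugation in $\PGL_2(\Q)^+$, its
fixed vertex $v'$ is the standard one. By Lemma~\ref{lem:cong}, the group
$\Gamma'$ contains a principal congruence subgroup of level prime to $p$.
Since $\Gamma$ normalizes $\Gamma'$, it fixes $v'$.

A component of $\mathcal Y_1\setminus\mathcal D$ is uniformized by a subgroup
of $\Gamma'\cap\gamma^{-1}\Gamma'\gamma$. This subgroup fixes both $v'$ and
$\gamma^{-1}v'$, and it has only one fixed point by Lemma~\ref{lem:cong}. So
$\gamma$ fixes $v'$ as well. Hence $\Gamma$ and $\gamma$ lie in
$\PGL_2(\Z_{(p)})^+$, and the tower is elliptic modular.
\end{proof}

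\begin{thebibliography}{99}

\bibitem{BL} A.~Beauville and Y.~Laszlo, \emph{Un lemme de descente},
C. R. Acad. Sci. Paris S\'er.~I \textbf{320} (1995), 335--340.

\bibitem{Beelen} P.~Beelen, \emph{A survey on recursive towers and Ihara's
constant}, arXiv:2203.03310.

\bibitem{BB} P.~Beelen and I.~Bouw, \emph{Asymptotically good towers and
differential equations}, Compos. Math. \textbf{141} (2005), 1405--1424.

\bibitem{E1} N.~Elkies, \emph{Explicit modular towers}, Proc. 35th Allerton
Conference on Communication, Control and Computing (1997);
arXiv:math/0103107.

\bibitem{E2} N.~Elkies, \emph{Explicit towers of Drinfeld modular curves},
European Congress of Mathematics (Barcelona, 2000), Vol.~II, Birkh\"auser,
2001, 189--198.

\bibitem{GS1} A.~Garcia and H.~Stichtenoth, \emph{A tower of Artin--Schreier
extensions of function fields attaining the Drinfeld--Vladut bound},
Invent. Math. \textbf{121} (1995), 211--222.

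\bibitem{GS2} A.~Garcia and H.~Stichtenoth, \emph{Skew pyramids of function
fields are asymptotically bad}, Coding Theory, Cryptography and Related Areas,
Springer, 2000.

\bibitem{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie
alg\'ebrique III, premi\`ere partie}, Publ. Math. IH\'ES \textbf{11} (1961).

\bibitem{GM} A.~Grothendieck and J.~Murre, \emph{The tame fundamental group of
a formal neighbourhood of a divisor with normal crossings on a scheme},
Lecture Notes in Math. 208, Springer, 1971.

\bibitem{HP1} E.~Hallouin and M.~Perret, \emph{Recursive towers of curves over
finite fields using graph theory}, Mosc. Math. J. \textbf{14} (2014);
arXiv:1212.3465.

\bibitem{HP2} E.~Hallouin and M.~Perret, \emph{A graph aided strategy to
produce good recursive towers over finite fields}, arXiv:1503.06591.

\bibitem{I1} Y.~Ihara, \emph{On modular curves over finite fields}, Discrete
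Subgroups of Lie Groups and Applications to Moduli (Bombay, 1973), Oxford
Univ. Press, 1975, 161--202.

\bibitem{I2} Y.~Ihara, \emph{Lifting curves over finite fields together with
the characteristic correspondence $\Pi+\Pi'$}, J. Algebra \textbf{75} (1982),
452--483.

\bibitem{I3} Y.~Ihara, \emph{On $(\infty\times p)$-adic uniformization of
curves mod $p$ with assigned many rational points}, RIMS K\^oky\^uroku
\textbf{2120} (2019).

\bibitem{K1} R.~Krishnamoorthy, \emph{Correspondences without a core}, Algebra
Number Theory \textbf{12} (2018); arXiv:1704.00335.

\bibitem{K2} R.~Krishnamoorthy, \emph{Rank 2 local systems, Barsotti--Tate
groups, and Shimura curves}, Algebra Number Theory \textbf{16} (2022);
arXiv:1711.04797.

\bibitem{LMS} W.-C.~W.~Li, H.~Maharaj and H.~Stichtenoth, \emph{New optimal
tame towers of function fields over small finite fields}, with an appendix by
N.~Elkies, Algorithmic Number Theory (Sydney, 2002), Springer, 2002, 372--389.

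\bibitem{Liehl} B.~Liehl, \emph{On the group $\SL_2$ over orders of arithmetic
type}, J. Reine Angew. Math. \textbf{323} (1981), 153--171.

\bibitem{Margulis} G.~Margulis, \emph{Discrete subgroups of semisimple Lie
groups}, Springer, 1991.

\bibitem{Mennicke} J.~Mennicke, \emph{On Ihara's modular group}, Invent. Math.
\textbf{4} (1967), 202--228.

\bibitem{M1} S.~Mochizuki, \emph{A theory of ordinary $p$-adic curves}, Publ.
RIMS \textbf{32} (1996), 957--1151.

\bibitem{M2} S.~Mochizuki, \emph{Correspondences on hyperbolic curves}, J. Pure
Appl. Algebra \textbf{131} (1998), 227--244.

\bibitem{Vaserstein} L.~Vaserstein, \emph{On the group $\SL_2$ over Dedekind
rings of arithmetic type}, Math. USSR-Sb. \textbf{18} (1972), 321--332.

\bibitem{DV} S.~Vl\u{a}du\c{t} and V.~Drinfeld, \emph{Number of points of an
algebraic curve}, Funct. Anal. Appl. \textbf{17} (1983), 53--54.

\end{thebibliography}
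\end{document}
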